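\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{pf}{\medskip\noindent\textbf{Proof}:\enspace}{\hfill$\Box$\medskip}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}

\title{\textbf{The claw bound for distance-regular graphs of large diameter}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distance-regular graph with valency $k$ has no large claws once $a_1^2$ exceeds about $2c_2k$. We will classify the distance-regular graphs of large diameter with $c_2\geq2$ that pass this threshold by an arbitrarily small power of $k$. More precisely, for every $\ep>0$ there is a number $D_0$ such that a distance-regular graph with diameter at least $D_0$, $c_2\geq 2$ and $a_1^2\geq c_2k^{1+\ep}$ is a Hamming, Johnson, Grassmann or bilinear forms graph. We will obtain the same conclusion for geometric graphs of large diameter with $c_2\geq2$, smallest eigenvalue $-m$ and $k\geq m^{2+\ep}$. No eigenvalue is assumed to be bounded, and the $Q$-polynomial property is not assumed.

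\bigskip\noindent
{\bf Key Words: distance-regular graph; claw bound; geometric graph; classical parameters}\\
{\bf Mathematics Subject Classification: 05E30}
\end{abstract}

\section{Introduction}

This paper is about distance-regular graphs in which every edge lies in many triangles. (The notation is explained in Section 2.) Koolen and Park \cite{kp} based their existence condition, and their finiteness theorem for Shilla graphs, on the claw bound: a co-clique of size $r$ in a local graph satisfies $r(a_1+1)-k\leq(c_2-1)\binom r2$. This bound also occurs in \cite{god,met91}. It starts to forbid large claws when $a_1^2$ is about $2c_2k$. For diameter two, the graphs beyond this threshold include Latin square graphs and block graphs of Steiner systems, which are far too numerous to list. We will show that for large diameter only four families remain.

\begin{theorem}\label{main1}
For every $\ep>0$ there is a number $D_0$ with the following property. If $\G$ is a distance-regular graph with diameter $D\geq D_0$, $c_2\geq2$ and
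$$a_1^2\geq c_2k^{1+\ep},$$
then $\G$ is a Hamming, Johnson, Grassmann or bilinear forms graph.
\end{theorem}

The exponent is best possible: the halved $n$-cube has $k=\binom n2$, $a_1=2(n-2)$ and $c_2=6$, so the statement fails for $\ep=0$. We will deduce Theorem~\ref{main1} from the next result.

\begin{theorem}\label{main2}
For every $\ep>0$ there is a number $D_0$ with the following property. If $\G$ is a geometric distance-regular graph with diameter $D\geq D_0$, $c_2\geq2$, smallest eigenvalue $-m$ and valency $k\geq m^{2+\ep}$, then $\G$ is a Hamming, Johnson, Grassmann or bilinear forms graph.
\end{theorem}

Koolen and Bang \cite[Conjecture 7.4]{kb} conjectured this conclusion for $D\geq3$ when $m$ is fixed and the graph is large enough, and Lv and Koolen \cite{lk2} obtained partial results. Theorem~\ref{main2} proves the conjecture for large diameter, with a nearly quadratic bound and with $D_0$ independent of $m$. For graphs that are assumed to have classical parameters, characterizations of this kind are due to Metsch \cite{met99} and to Lv and Koolen \cite{lk1}. Our task is to prove that the parameters are classical. In particular, the conjecture of Bannai and Ito \cite{bi}, that primitive distance-regular graphs of large diameter are $Q$-polynomial, holds in the range of Theorem~\ref{main1}.

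The sections are arranged as follows. Section 2 contains definitions and known results. In Section 3 we show that the graphs of Theorem~\ref{main1} are geometric. In Section 4 we show that large diameter forces the first few geometric parameters to be small. In Section 5 we construct convex subgraphs and use them to determine all the parameters, and in Section 6 we complete the proofs.

\section{Definitions and preliminaries}

We follow \cite{bcn}. Throughout, $\G$ is a finite distance-regular graph with diameter $D\geq3$, valency $k$, intersection numbers $a_i,b_i,c_i$ and eigenvalues $k=\theta_0>\theta_1>\cdots>\theta_D=-m$. We write $\G_i(x)$ for the set of vertices at distance $i$ from $x$, and put $\G(x):=\G_1(x)$ and $k_i:=|\G_i(x)|$. A set of vertices is {\em convex} if it contains every shortest path between two of its members.

A clique has at most $1+k/m$ vertices, and it is a {\em Delsarte clique} if equality holds. Every $\theta_D$-eigenvector sums to zero on a Delsarte clique \cite[Proposition 4.4.6]{bcn}. The graph $\G$ is {\em geometric} if it has a set of Delsarte cliques, called {\em lines}, such that each edge lies in exactly one line. We then also call the vertices {\em points}. Each point is on $m$ lines, and each line has $\ell:=1+k/m$ points.

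Let $\G$ be geometric. The following facts can be found in \cite{bhk}, \cite[Section 4]{kb} and \cite[Section 2]{lk2}. If a point $z$ has distance $i$ from a line $L$, then $i<D$, exactly $\psi_i$ points of $L$ are at distance $i$ from $z$, and the other $\ell-\psi_i>0$ points are at distance $i+1$. Here $\psi_i$ depends only on $i$. For $d(y,z)=i$ we define
$$\Sigma_y(z):=\{L\ni y\mid d(z,L)=i-1\}.$$
This is the set of lines through $y$ all of whose points are within distance $i$ of $z$. Its size $\tau_i$ depends only on $i$, with $\tau_0=0$, $\tau_1=\psi_0=1$ and $\tau_D=m$. We have
\begin{equation}\label{bc}
c_i=\tau_i\psi_{i-1},\qquad b_i=(m-\tau_i)(\ell-\psi_i).
\end{equation}
If $x$ is on a shortest path from $y$ to $z$, then $\Sigma_y(x)\subseteq\Sigma_y(z)$. The sequences $(\tau_i)$ and $(\psi_i)$ are non-decreasing, and
\begin{equation}\label{half}
\tau_i+\tau_j\leq m\quad(i+j\leq D),\qquad \psi_i+\psi_j\leq\ell\quad(i+j<D).
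\end{equation}
If $c_2\geq2$, then $\psi_1\leq\tau_2$, and so $\tau_2\geq2$.

For a positive integer $q$ put $[i]:=1+q+\cdots+q^{i-1}$. The graph $\G$ has {\em classical parameters} $(D,q,\alpha,\beta)$ if $c_i=[i](1+\alpha[i-1])$ and $b_i=([D]-[i])(\beta-\alpha[i])$ for all $i$. We will use the following two results.

\begin{theorem}\label{metsch}{\bf (Metsch \cite[Result 2.1]{met99})}
Let $r$ be a positive integer with $(r+1)(a_1+1)-k>(c_2-1)\binom{r+1}2$ and $a_1+1>(c_2-1)(2r-1)$. Consider the maximal cliques with at least $a_1+2-(c_2-1)(r-1)$ vertices. Each edge lies in exactly one of them, and each vertex lies in at most $r$ of them.
\end{theorem}

\begin{theorem}\label{lvk}{\bf (Lv and Koolen \cite[Theorem 1]{lk1})}
Let $\G$ have classical parameters $(D,q,\alpha,\beta)$ with $q\geq1$, $\alpha\leq q$ and $\beta\geq5q^3[D]$. Then $\G$ is a Hamming, Johnson, Grassmann, bilinear forms or Doob graph, a halved cube, or the Gosset graph.
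\end{theorem}

The bound on $\beta$ in \cite{lk1} is more precise. It is needed only for $q\geq2$, and it is less than $5q^3[D]$ when $\alpha\leq q$.

\section{Geometric distance-regular graphs}

In this section we first give a sufficient condition for a graph to be geometric. Then we prove two lemmas on lines. The use of the kernel of the incidence matrix in the first proof follows \cite{god} and \cite[Section 4]{lk1}.

\begin{proposition}\label{geom}
If $a_1^2\geq24c_2k$, then $\G$ is geometric and $m\leq3k/a_1$.
\end{proposition}
\begin{pf}
Put $r:=\lceil2k/a_1\rceil\leq3k/a_1$, so that $rc_2\leq a_1/8$. Then Theorem~\ref{metsch} applies, and we call its cliques lines. They have at least $a_1/2$ vertices, so a set $B$ of vertices contains at most $2r|B|/a_1\leq|B|/4$ lines.

Let $t_x\leq r$ be the number of lines on $x$. Then $t_x\geq m$, with equality if and only if all these lines are Delsarte cliques. Put $B:=\{x\mid t_x>m\}$. We must show that $B$ is empty.

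Let $A$ be the adjacency matrix, let $n$ be its order, and let $W$ be the space of vectors that sum to zero on every line. Then $\dim W\geq3n/4$. For $v\in W$ we have
$$0=\sum_L\Big(\sum_{x\in L}v_x\Big)^2=v^{T}(A+mI)v+\sum_x(t_x-m)v_x^2 .$$
Hence $v$ lies in the $\theta_D$-eigenspace $U$ and vanishes on $B$. Inside $U$, the subspace $W$ is defined by one equation for each line that is not a Delsarte clique, and these lines are contained in $B$. So the restriction of $U$ to $B$ has dimension at most $|B|/4$.

The orthogonal projection onto $U$ has constant diagonal $\dim U/n\geq3/4$. Its principal submatrix on $B$ has eigenvalues in $[0,1]$, and therefore has rank at least $3|B|/4$. It follows that $B=\emptyset$.
\end{pf}

From now on $\G$ is geometric. We call two lines {\em $i$-close} if every point of one is within distance $i$ of every point of the other. Consider the following property, which is trivial for $i=1$.

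\medskip\noindent
$(P_i)$: Whenever $d(y,L)=i-1$, the set $\Sigma_y(z)$ is the same for all $z\in L\cap\G_i(y)$.

\begin{lemma}\label{close}
Let $1\leq i<D$ and $d(y,L)=i-1$, and let $N$ be a line through $y$. If $N$ is $i$-close to $L$, then $N\in\Sigma_y(z)$ for all $z\in L\cap\G_i(y)$. Otherwise this holds for at most $\psi_i$ of these points $z$, and not for all of them.

Consequently, $(P_i)$ holds if and only if for all such $y$ and $L$ exactly $\tau_i$ lines through $y$ are $i$-close to $L$. In particular, $(P_i)$ holds if $m\psi_i<\ell-\psi_{i-1}$.
\end{lemma}
\begin{pf}
The first assertion is clear. If $N$ is not $i$-close to $L$, take $p\in L$ and $p'\in N$ at distance $i+1$. Then $p\in\G_i(y)$ and $N\notin\Sigma_y(p)$. Moreover, each $z\in L\cap\G_i(y)$ with $N\in\Sigma_y(z)$ is one of the $\psi_i$ points of $L$ at distance $i$ from $p'$. Finally, if $m\psi_i<\ell-\psi_{i-1}$, then for some $z$ the set $\Sigma_y(z)$ consists of $i$-close lines only.
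\end{pf}

\begin{lemma}\label{design}
Let $1\leq i<D$, let $w$ be a point, and choose $z\in\G_i(w)$ uniformly at random. Let $L\neq L'$ be lines through $w$, and let $p\neq p'$ be points of $L\setminus\{w\}$. Then:
\begin{description}
\item[$(i)$] $\Pr(L\in\Sigma_w(z))=\frac{\tau_i}m$ and $\Pr(L,L'\in\Sigma_w(z))=\frac{\tau_i(\tau_i-1)}{m(m-1)}$;
\item[$(ii)$] $\Pr(p\in\G_{i-1}(z))=\frac{c_i}k$ and $\Pr(p,p'\in\G_{i-1}(z))\leq\frac{c_i}k\cdot\frac{\psi_{i-1}-1}{\ell-\psi_{i-1}}$.
\end{description}
\end{lemma}
\begin{pf}
The first formula in $(ii)$ is standard, and summing it over $L\setminus\{w\}$ gives the first formula in $(i)$.

There are $(\ell-1)(\ell-\psi_1)$ pairs $(x,x')\in L\times L'$ at distance two. For each of them, $\G_{i-1}(x)\cap\G_{i+1}(x')$ is a subset of $\G_i(w)$ of the same size. Together these sets contain each $z$ with $L\in\Sigma_w(z)$ and $L'\notin\Sigma_w(z)$ exactly $\psi_{i-1}(\ell-\psi_i)$ times, and no other $z$. Hence $\Pr(L,L'\in\Sigma_w(z))$ does not depend on the two lines, and $(i)$ follows by averaging.

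The number $e:=|\G_{i-1}(x)\cap\G_i(x')|=k_ic_i/k$ is the same for all adjacent $x,x'$. By double counting, there are $e(\ell-1)/(\ell-\psi_{i-1})$ points $z$ of $\G$ with $d(z,L)=d(z,p)=i-1$. Exactly $e$ of them are at distance $i$ from $p'$. This leaves $e(\psi_{i-1}-1)/(\ell-\psi_{i-1})$ points, which proves $(ii)$.
\end{pf}

\section{The first geometric parameters}

In this section and the next we fix $\gamma$ with $0<\gamma\leq1$ and put
$$J:=\lceil3/\gamma\rceil,\qquad\delta:=\frac1{4J+8}<\frac{\gamma}{12}.$$
We assume that $\G$ is geometric, that
\begin{equation}\label{standing}
c_2\geq2\qquad\mbox{and}\qquad\ell\geq k^{\gamma}m,
\end{equation}
and that $D$ and $k$ are sufficiently large in terms of $\gamma$. In particular, $m\leq\sqrt k<\ell$ and $m\leq\ell/10$. Our aim here is the following result.

\begin{proposition}\label{small}
We have $\tau_J\leq k^{\delta}$, and $(P_i)$ holds for all $i\leq J$.
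\end{proposition}

We need two lemmas. The first one will be used when $\theta_1$ is large. Related bounds on $\psi_j$ are given in \cite[Section 3]{lk2}. Let $u_0=1$, $u_1=\theta_1/k$, $u_2,\ldots,u_D$ be the standard sequence of $\theta_1$, so that $c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta_1u_i$.

\begin{lemma}\label{gram}
If $2j<D$ and $u_0,\ldots,u_j$ are positive, then $u_0>\cdots>u_{j+1}$ and $\max\{\tau_j,\psi_j\}\leq64(j+1)^2/u_j^2$.
\end{lemma}
\begin{pf}
We may assume $j\geq1$. Put $e:=1-u_1$. Summing the recurrence gives $k_ib_i(u_i-u_{i+1})=ke\sum_{h\leq i}k_hu_h$, so $u_i-u_{i+1}\geq eu_i$ for $i\leq j$. Take unit vectors $\hat x$ with $\langle\hat x,\hat y\rangle=u_{d(x,y)}$ \cite[Proposition 4.4.1]{bcn}. By the triangle inequality, $\|\hat x-\hat y\|^2\leq2e\,d(x,y)^2$.

Suppose that $2a$ vectors have mutual squared distance $\rho$, and that the inner products of a vector $v$ with $a$ of them exceed its inner products with the other $a$ by at least $g>0$. The sum of the first $a$ vectors minus the sum of the others has squared norm $a\rho$. Hence, by the Cauchy--Schwarz inequality,
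\begin{equation}\label{cs}
ag^2\leq\rho\|v\|^2 .
\end{equation}

Let $d(z,L)=j$. As $\psi_j\leq\ell/2$, we can apply (\ref{cs}) with $a=\psi_j$ to vectors $\hat x$ with $x\in L$, taking for $v$ the vector $\hat z$ minus the centroid of $L$. Here $\rho=2e$, $g=eu_j$ and $\|v\|^2\leq2e(j+1)^2$. This gives $\psi_j\leq4(j+1)^2/u_j^2$.

Let $d(z,w)=j$. The vectors $\hat L:=\sum_{x\in L}\hat x$, for the lines $L$ through $w$, are equidistant with $\rho\leq8e\ell^2$. We have $\langle\hat z,\hat L\rangle\geq\ell u_j$ if $L\in\Sigma_w(z)$, and $\langle\hat z,\hat L\rangle=\ell u_j-(\ell-\psi_j)(u_j-u_{j+1})$ otherwise. As $\tau_j\leq m/2$, we can apply (\ref{cs}) with $a=\tau_j$, $v=\hat z-\hat w$ and $g=\ell eu_j/2$. This gives $\tau_j\leq64j^2/u_j^2$.
\end{pf}

The second lemma shows that a large increment of the sequence $(\tau_i)$ forces a much larger term later on.

\begin{lemma}\label{growth}
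Let $M<D$ and $K\geq4M$, and suppose that $\tau_M\leq m/K$, $\psi_M\leq\ell/K$ and $\ell\geq2Km$. Let $j\geq1$, $i\geq j+2$ and $i+j\leq M$. Then:
\begin{description}
\item[$(i)$] if $(P_{j+1})$ fails, then $\tau_{i+j}\geq K/24$;
\item[$(ii)$] if $\tau_i\geq K/24$, then $\tau_{i+j}\geq(\tau_{j+1}-\tau_j)K/400$.
\end{description}
\end{lemma}
\begin{pf}
Fix $w$ and $y$ at distance $j$, and choose $z\in\G_i(w)$ uniformly at random. Let $V$ be the event $d(z,y)=i+j$. Its probability is
$$\pi=\frac{b_ib_{i+1}\cdots b_{i+j-1}}{b_0b_1\cdots b_{j-1}}\geq(1-2/K)^j\geq\frac12 .$$
If $V$ occurs, then $\G(w)\cap\G_{i-1}(z)\subseteq\G(w)\cap\G_{j+1}(y)$. For $p$ in the latter set, the event ``$V$ and $d(z,p)=i-1$'' says exactly that $z\in\G_{i-1}(p)\cap\G_{i+j}(y)$, so its probability does not depend on $p$. Let $\mathcal L$ be the set of lines through $w$ that are not in $\Sigma_w(y)$. For such $p$, and for $L\in\mathcal L$, we obtain
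\begin{equation}\label{first}
\Pr(V,\ d(z,p)=i-1)=\frac{\pi c_i}{b_j}\geq\frac{c_i}{2k},\qquad
\Pr(V,\ L\in\Sigma_w(z))=\frac{\pi\tau_i}{m-\tau_j}\geq\frac{\tau_i}{2m}.
\end{equation}
We will use the inequality $\Pr(V,\ X>0)\geq\mathbb E(X1_V)^2/\mathbb E(X^2)$ for a non-negative random variable $X$. In this proof, close means $(j+1)$-close.

Let $L\in\mathcal L$, and let $\tau_{j+1}-e(L)$ be the number of lines through $y$ close to $L$. We first show that
\begin{equation}\label{defect}
\tau_{i+j}\geq e(L)K/24.
\end{equation}
Assume $e(L)\geq1$ and put $\psi:=\psi_{i-1}\geq\psi_{j+1}$. For a line $N\ni y$ that is not close to $L$, let $G_N:=\{p\in L\cap\G_{j+1}(y)\mid N\in\Sigma_y(p)\}$. By Lemma~\ref{close},
$$|G_N|\leq\psi\qquad\mbox{and}\qquad\sum_N|G_N|=e(L)(\ell-\psi_j)\geq e(L)\ell/2 .$$
In particular $\psi\geq\ell/(2m)\geq K$. Put $X_N:=|G_N\cap\G_{i-1}(z)|$. By (\ref{first}) and Lemma~\ref{design}$(ii)$,
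$$\Pr(V,\ X_N>0)\geq\frac{|G_N|\,c_i/k}{4(1+2\psi^2/\ell)} .$$
This event implies that $L\in\Sigma_w(z)$ and that $N$ is one of the $\tau_{i+j}$ lines of $\Sigma_y(z)$. So the sum of these probabilities is at most $\tau_{i+j}\tau_i/m$. As $c_i/k\geq\tau_i\psi/(m\ell)$, we find
$$\tau_{i+j}\geq\frac{e(L)}{8(1/\psi+2\psi/\ell)}\geq\frac{e(L)K}{24}.$$
This proves (\ref{defect}). If $(P_{j+1})$ fails, we can choose $w$, $y$ and $L$ with $e(L)\geq1$, and $(i)$ follows.

For $(ii)$, put $t:=\tau_{j+1}-\tau_j$. By (\ref{defect}) we may assume that $e(L)\leq t/2$ for all $L\in\mathcal L$. For a line $N\ni y$ not in $\Sigma_y(w)$, let $n_N$ be the number of lines of $\mathcal L$ close to $N$, and let $Y_N$ be the number of these that lie in $\Sigma_w(z)$. Then $\sum_Nn_N\geq|\mathcal L|t/2\geq mt/4$. The lines counted by $n_N$ lie in $\Sigma_w(p')\setminus\Sigma_w(y)$ for any $p'\in N\cap\G_{j+1}(w)$, so $n_N\leq t$. By (\ref{first}) and Lemma~\ref{design}$(i)$,
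$$\Pr(V,\ Y_N>0)\geq\frac{n_N\tau_i/m}{4(1+t\tau_i/m)} .$$
This event also implies $N\in\Sigma_y(z)$. Summing over $N$ gives
$$\tau_{i+j}\geq\frac t{16(1/\tau_i+t/m)}\geq\frac{tK}{400},$$
as required.
\end{pf}

\noindent\textbf{Proof of Proposition~\ref{small}}:
Put $\eta:=\delta/(16J^2)$, $K:=k^{\eta}$, $K_1:=K^{5J}$ and $M:=2^{\lceil2/\eta\rceil+1}J$. The number $M$ depends only on $\gamma$, so we may assume $D\geq2M+3$. Put $\lambda:=\theta_1+m$.

\medskip\noindent\textbf{Claim 1}: $\lambda\geq\tau_M\ell+m\psi_M/4$.

\medskip\noindent\textbf{Proof of claim}:
By \cite[p.~130]{bcn}, $\lambda$ is the largest eigenvalue of the symmetric tridiagonal matrix with diagonal entries
$$d_i=m+k-b_i-c_{i+1}=\tau_i\ell+(m-\tau_i-\tau_{i+1})\psi_i\qquad(0\leq i<D)$$
and entry $\sqrt{b_ic_i}$ in position $(i-1,i)$. If $\tau_{M+1}\leq m/4$, the claim follows from $\lambda\geq d_M$. Otherwise $c_{M+1}\geq m\psi_M/4$. By (\ref{half}) we have $b_{M+1}\geq m\ell/4$ and $d_M,d_{M+1}\geq\tau_M\ell$. Now the claim follows from $\lambda\geq\min\{d_M,d_{M+1}\}+\sqrt{b_{M+1}c_{M+1}}$.

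\medskip\noindent\textbf{Claim 2}: Let $K\leq Q\leq4K_1$. Suppose that $\lambda-\tau_i\ell\geq k/Q$ for every $i<J$ with $\tau_i\leq Q^{3J}$. Then the proposition holds.

\medskip\noindent\textbf{Proof of claim}:
Note that $Q^{3J}\leq k^{\delta}$. We show by induction that $u_i\geq(2Q)^{-i}$ for $i\leq J$. If this holds up to $i$, then Lemma~\ref{gram} gives $\tau_i,\psi_i\leq Q^{3J}$, as $k$ is large. By (\ref{bc}), the recurrence can be written as
$$(\lambda-\tau_i\ell)u_i=c_i(u_{i-1}-u_i)+(m-\tau_i)\psi_iu_i+b_iu_{i+1}.$$
For $i<J$ it yields $b_iu_{i+1}\geq ku_i/Q-2m\psi_i\geq ku_i/(2Q)$, since $m\leq\sqrt k$ and $Q^{6J}\leq\sqrt k$. This completes the induction. Hence $\tau_J,\psi_J\leq k^{\delta}$. Then $m\psi_J<\ell/2$, and Lemma~\ref{close} gives $(P_i)$ for $i\leq J$.

\medskip
If $\psi_M\geq\ell/K_1$, then by Claim 1 we can apply Claim 2 with $Q=4K_1$. So assume $\psi_M<\ell/K_1$.

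If $m<K_1/2$, then $\tau_J\leq m\leq k^{\delta}$ and $m\psi_J<\ell/2$, and we are done by Lemma~\ref{close}. So assume $m\geq K_1/2$.

If $\tau_M\geq m/K$, then $\lambda\geq m\ell/K$ by Claim 1. As $(2K)^{3J}\leq m/(2K)$, we can apply Claim 2 with $Q=2K$. So assume $\tau_M<m/K$.

Now Lemma~\ref{growth} applies. Suppose that the proposition is false. Then $\tau_{2J}\geq K/24$, either directly or by Lemma~\ref{growth}$(i)$ with $i=j+2$. Whenever $\tau_n\geq K/24$ and $2n\leq M$, there is an index $j<n$ with $\tau_{j+1}-\tau_j\geq\tau_n/n>1$, and necessarily $j\geq1$. Lemma~\ref{growth}$(ii)$ with $i=n+1$ then gives
$$\tau_{2n}\geq\frac{K\tau_n}{400n}\geq\sqrt K\,\tau_n .$$
Starting from $n=2J$ and doubling $\lceil2/\eta\rceil$ times, we reach $\tau_M\geq k$. This is a contradiction.\hfill$\Box$

\section{Convex subgraphs and classical parameters}

Put $q:=\tau_2-1$ and $\alpha:=\psi_1-1$, so that $q\geq1$ and $0\leq\alpha\leq q$. In this section we will prove the following statement by induction on $j$. It holds for $j=2$ by definition.

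\medskip\noindent
$(H_j)$: $\tau_i=[i]$ for all $i\leq j$, and $\psi_i=1+\alpha[i]$ for all $i<j$.

\medskip
We first construct convex subgraphs. Their definition is modelled on that of Brouwer and Wilbrink \cite{bw} for near polygons. Convex subgraphs of diameter two also play a central role in \cite{met99,lk1,lk2}. For $d(y,z)=j$ put
$$\Delta(y,z):=\{x\mid d(y,x)\leq j\mbox{ and }\Sigma_y(x)\subseteq\Sigma_y(z)\}.$$

\begin{lemma}\label{convex}
Let $2\leq j<D$, $d(y,z)=j$ and $F:=\Sigma_y(z)$. Suppose that $\tau_1<\cdots<\tau_j$, that $(P_i)$ holds for $i\leq j$, and that the following condition holds.
\begin{description}
\item[$(*)$] If $x\in\Delta(y,z)$, if $x'\in\G(x)$ with $d(y,x')=d(y,x)+1\leq j$, and if $F$ meets $\Sigma_y(x')\setminus\Sigma_y(x)$, then $\Sigma_y(x')\subseteq F$.
\end{description}
Then $\Delta:=\Delta(y,z)$ is convex of diameter $j$, it contains the line through any two of its adjacent points, and each of its points is on exactly $\tau_j$ lines contained in $\Delta$. Moreover, for $p\in\Delta$ and $i\leq j$,
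\begin{equation}\label{kappa}
|\Delta\cap\G_i(p)|=\kappa_i:=\prod_{h=0}^{i-1}\frac{(\tau_j-\tau_h)(\ell-\psi_h)}{c_{h+1}} .
\end{equation}
\end{lemma}
\begin{pf}
Let $x\in\Delta\cap\G_i(y)$. The set $\Delta$ contains all shortest paths from $y$ to $x$. So, by $(P_i)$, it contains the $\tau_i$ lines of $\Sigma_x(y)$.

Suppose $i<j$. Join a line $L\ni x$ not in $\Sigma_x(y)$ to a line $N\ni y$ not in $\Sigma_y(x)$ if they are $(i+1)$-close. By Lemma~\ref{close}, the lines joined to $L$ form the set $\Sigma_y(x')\setminus\Sigma_y(x)$ for any $x'\in L\cap\G_{i+1}(y)$, and similarly for $N$. So this bipartite graph is regular of valency $\tau_{i+1}-\tau_i>0$. By $(*)$, a line joined to a member of $F$ is joined only to members of $F$. Hence there are exactly $\tau_j-\tau_i$ such lines $L$. They are contained in $\Delta$, and they carry all the neighbours of $x$ in $\Delta\cap\G_{i+1}(y)$. It follows that (\ref{kappa}) holds for $p=y$, that $|\Delta|=\kappa_0+\cdots+\kappa_j$, and that each point of $\Delta$ is on at least $\tau_j$ lines contained in $\Delta$.

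Now let $p\in\Delta$ be arbitrary and $i<j$. Counting the edges between $\G_i(p)$ and $\G_{i+1}(p)$ that lie on lines contained in $\Delta$, we get
$$c_{i+1}\,|\Delta\cap\G_{i+1}(p)|\geq(\tau_j-\tau_i)(\ell-\psi_i)\,|\Delta\cap\G_i(p)| .$$
Thus $|\Delta\cap\G_i(p)|\geq\kappa_i$ for all $i\leq j$, and the value of $|\Delta|$ forces equality throughout. So every point of $\Delta$ is within distance $j$ of $p$, and all its edges towards $p$ lie on lines contained in $\Delta$. All the assertions follow.
\end{pf}

In the situation of Lemma~\ref{convex}, if $x,x'\in\Delta$, then the lines of $\Sigma_x(x')$ are contained in $\Delta$. If moreover $d(x,x')=j$, they are all the lines of $\Delta$ through $x$, and therefore $\Delta\subseteq\Delta(x,x')$. If the lemma also applies to $x$ and $x'$, then comparing sizes gives $\Delta=\Delta(x,x')$.

We call a set $\Sigma_y(z)$ with $d(y,z)=2$ a {\em block} at $y$.

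\begin{lemma}\label{block}
Any two lines through $y$ lie in exactly one block at $y$.
\end{lemma}
\begin{pf}
By Lemma~\ref{design}$(i)$, the number of points $z\in\G_2(y)$ such that $\Sigma_y(z)$ contains both lines is $q(\ell-1)(\ell-\psi_1)/\psi_1>0$. It suffices to show that each block containing the two lines arises from more than half of these points.

Starting from such a point $z$, move along a line of $\Sigma_z(y)$ to another point $z_1\in\G_2(y)$. Then move along a different line of $\Sigma_{z_1}(y)$ to a point $z_2\in\G_2(y)\cap\G_2(z)$. By $(P_2)$, we have $\Sigma_y(z_2)=\Sigma_y(z)$. There are at least $\tau_2q(\ell-2\psi_1)^2$ such paths, and each $z_2$ is reached at most $c_2=\tau_2\psi_1$ times. As $\psi_1\leq m\leq\ell/10$, we obtain more than $q\ell^2/(2\psi_1)$ points $z_2$.
\end{pf}

So $(*)$ holds for $j=2$. We call the resulting convex sets {\em planes}. Two meeting lines $N$ and $L$ lie in a unique plane $\langle N,L\rangle$.

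A set $F$ of lines through $y$ is {\em closed} if it contains the block through any two of its members. Let $F$ be closed, and let $N\notin F$ be a line through $y$. The blocks joining $N$ to the members of $F$ are distinct, and any two of them share only $N$. Hence
\begin{equation}\label{jump}
\mbox{a closed set that properly contains $F$ has at least $1+q|F|$ members.}
\end{equation}
For $w\in N\setminus\{y\}$, let $F^w$ consist of $N$ and all lines through $w$ in the planes $\langle N,L\rangle$ with $L\in F$. For the same reason, $|F^w|=1+q|F|$.

If $\Sigma_y(z)$ is closed, then
\begin{equation}\label{transport}
\Sigma_y(z)^w\subseteq\Sigma_w(z)\qquad\mbox{for }w\in\G(y)\mbox{ with }d(z,w)=d(z,y)+1.
\end{equation}
Indeed, let $x$ be a point of $L\in\Sigma_y(z)$ nearest to $z$. Then $d(x,w)=2$, the lines of $\langle N,L\rangle$ through $w$ form $\Sigma_w(x)$, and $\Sigma_w(x)\subseteq\Sigma_w(z)$.

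\begin{lemma}\label{flats}
Assume $(H_j)$, where $2\leq j<D$, and let $1\leq i\leq j$. Then $(P_i)$ holds. If $d(w,z)=i$, then $\Sigma_w(z)$ is closed, it is the smallest closed set containing some $i$ of its lines, and equality holds in {\rm(\ref{transport})}. If $i\geq2$, then Lemma~\ref{convex} applies to all pairs at distance $i$.
\end{lemma}
\begin{pf}
We use induction on $i$, the case $i=1$ being trivial. Equality holds in (\ref{transport}) because $[i]=1+q[i-1]$. So for each $N\in\Sigma_w(z)$, the set $\Sigma_w(z)$ is a union of blocks containing $N$. Hence it is closed. By (\ref{jump}), it is generated by $i$ lines.

If $d(w,L)=i-1$, choose $y\in\G(w)$ with $d(y,L)=i-2$. For all $z\in L\cap\G_i(w)$ we have $z\in\G_{i-1}(y)$ and $\Sigma_w(z)=\Sigma_y(z)^w$. So $(P_{i-1})$ implies $(P_i)$. Finally, $(*)$ follows by applying (\ref{jump}) to the closed sets $\Sigma_y(x)$ and $F\cap\Sigma_y(x')$.
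\end{pf}

The next two lemmas concern two points of a line that are both nearest to a given point.

\begin{lemma}\label{linked}
Assume $(H_j)$, where $2\leq j<D$. Let $d(z,N)=j$ and $y\in N\cap\G_j(z)$. Then exactly $\alpha[j]$ points $y'\neq y$ of $N\cap\G_j(z)$ satisfy $\Sigma_z(y)\cap\Sigma_z(y')\neq\emptyset$. In particular, $\psi_j\geq1+\alpha[j]$.
\end{lemma}
\begin{pf}
More generally, let $d(z,N)=i$ with $1\leq i\leq j$. Call distinct points $y,y'\in N\cap\G_i(z)$ {\em linked} with respect to $z$ if they have a common neighbour in $\G_{i-1}(z)$. We prove the following by induction on $i$.
\begin{description}
\item[$(a)$] If $i\geq2$, then $y$ and $y'$ are linked if and only if $\Sigma_z(y)\cap\Sigma_z(y')\neq\emptyset$.
\item[$(b)$] Linked points have exactly $\psi_{i-1}$ common neighbours in $\G_{i-1}(z)$.
\item[$(c)$] Exactly $\alpha[i]$ points are linked to $y$.
\end{description}
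Each of the $c_i=[i]\psi_{i-1}$ points of $\G(y)\cap\G_{i-1}(z)$ has $\alpha$ further neighbours on $N$, all in $\G_i(z)$. So $(b)$ implies $(c)$. For $i=1$, statement $(b)$ is trivial.

Let $i\geq2$ and put $I:=\Sigma_z(y)\cap\Sigma_z(y')$. Let $L\in I$, and take $x,x'\in L$ with $d(x,y)=d(x',y')=i-1$. If $d(x,y')=i$, then $x'$ and $y$ lie on shortest paths from $x$ to $y'$, so $\Delta(x,y')$ contains $L$ and $N$. This is impossible, because $\Delta(x,y')$ has diameter $i$ and $N$ has a point at distance $i+1$ from $z\in L$. Thus $d(x,y')=i-1$. It follows that exactly $|I|\psi_{i-1}$ neighbours $x$ of $z$ are at distance $i-1$ from both $y$ and $y'$.

Since $\psi_{i-1}=1+\alpha[i-1]$, statement $(c)$ for $i-1$ shows that $y$ and $y'$ are linked with respect to each such $x$. So they have $\psi_{i-2}$ common neighbours in $\G_{i-2}(x)$. Let $t$ be the number of their common neighbours in $\G_{i-1}(z)$. Double counting gives
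$$t\,[i-1]\psi_{i-2}=|I|\psi_{i-1}\psi_{i-2},$$
which proves $(a)$.

If $g$ is one of these $t$ points, then the closed set $I$ contains $\Sigma_z(g)$. Also $I\neq\Sigma_z(y)$, for otherwise $\Delta(z,y)$ would contain $y'$ and hence $N$. By (\ref{jump}), $|I|=[i-1]$. Therefore $t=\psi_{i-1}$, which is $(b)$.
\end{pf}

\begin{lemma}\label{level}
Assume $(H_j)$, where $2\leq j<D$, and assume $\psi_j=1+\alpha[j]$. Let $d(x,N)=j$, and let $y,w$ be distinct points of $N\cap\G_j(x)$. Then $\Sigma_w(x)\subseteq\Sigma_y(x)^w$.
\end{lemma}
\begin{pf}
Let $L\in\Sigma_y(x)$ and $\Pi:=\langle N,L\rangle$. The plane $\Pi$ has diameter two and meets both $\G_{j-1}(x)$ and $\G_{j+1}(x)$. So its points are at distance $j-1$, $j$ or $j+1$ from $x$. Put $Z:=\Pi\cap\G_{j-1}(x)$. Every line of $\Pi$ that meets $Z$ does so in $\psi_{j-1}$ points.

A point $v\in\Pi\cap\G_j(x)$ is on at most one such line. Otherwise the closed set $\Sigma_v(x)$ would contain all the lines of $\Pi$ through $v$. Then $\Pi$ would lie in $\Delta(v,x)$, which contains $x$ and has diameter $j$.

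Each point of $\Pi$ has $\psi_1$ neighbours on every line of $\Pi$ that does not contain it. By the previous paragraph, the neighbours on $L$ of a point of $Z\setminus L$ all lie in $Z$. Counting the edges between $Z\setminus L$ and $Z\cap L$, we get $(|Z|-\psi_{j-1})\psi_1=\psi_{j-1}q(\psi_{j-1}-1)$. Thus
$$|Z|\psi_1=\psi_{j-1}(1+\alpha+q\alpha[j-1])=\psi_{j-1}\psi_j .$$
The left side is the number of edges between $Z$ and $N$. Only the $\psi_j$ points of $N\cap\G_j(x)$ can have neighbours in $Z$, and each has at most $\psi_{j-1}$. Hence all of them have such neighbours. In particular, $\Sigma_w(x)$ contains a line of $\Pi$, and this line is not $N$.

The $\tau_j$ choices of $L$ give $\tau_j$ distinct lines in $\Sigma_w(x)\cap\Sigma_y(x)^w$. These are all the lines of $\Sigma_w(x)$.
\end{pf}

We now show that a deviation from the classical parameters produces convex subgraphs that meet in a single point.

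\begin{lemma}\label{key}
Let $2\leq j<D$, and suppose that $(H_j)$ holds and $(H_{j+1})$ fails. Let $d(z,y)=j$ and $w\in\G(y)\cap\G_{j+1}(z)$. Then there is a point $y'\in\G(w)\cap\G_j(z)$ with $\Delta(y,z)\cap\Delta(y',z)=\{z\}$.
\end{lemma}
\begin{pf}
By convexity, if the two sets share a second point, then they share a line through $z$. So it suffices to find $y'$ with $\Sigma_z(y)\cap\Sigma_z(y')=\emptyset$. Let $N$ be the line through $y$ and $w$. If $\psi_j>1+\alpha[j]$, then Lemma~\ref{linked} provides such a point on $N$.

So let $\psi_j=1+\alpha[j]$, and put $F:=\Sigma_y(z)$. Then $\tau_{j+1}\neq[j+1]=|F^w|$. By (\ref{transport}), there is a line $N'\in\Sigma_w(z)\setminus F^w$. Take $y'\in N'\cap\G_j(z)$.

Suppose that $L\in\Sigma_z(y)\cap\Sigma_z(y')$, and take $x\in L$ with $d(x,y')=j-1$. Then $d(x,w)=j$ and $N'\in\Sigma_w(x)$. As $x\in\Delta(y,z)$, we have $\Sigma_y(x)\subseteq F$. In particular $N\notin\Sigma_y(x)$, so $d(x,N)=d(x,y)$. Now $\Sigma_w(x)\subseteq\Sigma_y(x)^w$, by Lemma~\ref{flats} if $d(x,y)=j-1$ and by Lemma~\ref{level} if $d(x,y)=j$. Hence $N'\in F^w$, a contradiction.
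\end{pf}

There are too few convex subgraphs for this to happen. The following count is similar in spirit to the Singleton bound for codes.

\begin{proposition}\label{classical}
The graph $\G$ has classical parameters $(D,q,\alpha,\ell-1)$, and $m=[D]$.
\end{proposition}
\begin{pf}
By (\ref{bc}), it suffices to prove $(H_D)$. Suppose that $(H_j)$ holds and $(H_{j+1})$ fails, where $2\leq j<D$. Fix $y$ and $z_0$ at distance $j$, and put $\Delta:=\Delta(y,z_0)$ and $X:=\Delta\cap\G_j(y)$. For $w\in\G(y)$ put $X_w:=\Delta\cap\G_{j+1}(w)$. Then $X$ is the union of the sets $X_w$, and $\Delta(y,z)=\Delta$ for all $z\in X$.

For each $z\in X_w$ choose $y'$ as in Lemma~\ref{key}. The pair $(y',\Sigma_{y'}(z))$ determines $\Delta(y',z)$, and hence it determines $z$. Therefore
\begin{equation}\label{inj}
z\mapsto(y',\Sigma_{y'}(z))\quad\mbox{is injective on }X_w .
\end{equation}

First suppose $j\geq J$. For a fixed point $y'$, each set $\Sigma_{y'}(z)$ with $z\in\G_j(y')$ arises from exactly $\kappa_j$ points $z$, by (\ref{kappa}). So there are $k_j/\kappa_j$ such sets. By (\ref{inj}), $\kappa_j=|X|\leq k^2k_j/\kappa_j$. On the other hand, for $h<j$ we have $\psi_h\leq[h+1]\leq m$, $c_{h+1}\leq[h+1]^2$ and $\tau_j-\tau_h\geq[j-h]$. Hence
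$$\frac{\kappa_j^2}{k_j}=\prod_{h=0}^{j-1}\frac{(\tau_j-\tau_h)^2(\ell-\psi_h)}{c_{h+1}(m-\tau_h)}\geq\Big(\frac{\ell-m}m\Big)^j\geq(k^{\gamma}-1)^J>k^2,$$
a contradiction.

Now suppose $j<J$. By Proposition~\ref{small}, $(P_{j+1})$ holds and $\tau:=\tau_{j+1}\leq k^{\delta}$. Choose $w$ with $z_0\in X_w$, and put $E:=\Sigma_w(z_0)$. For $z\in X_w$, the lines of $\Delta$ through $z$ lie in $\Sigma_z(w)$. By $(P_{j+1})$, moving along one of them to another point of $X_w$ does not change $\Sigma_w(z)$.

Make two such moves from $z_0$, along different lines, ending at distance two from $z_0$. Each move can be made in at least $\ell-\psi_j-\psi_1\geq\ell/3$ ways, as $\psi_j\leq\ell/2$ and $\psi_1\leq\ell/10$. So at least $\ell^2/(9c_2)$ points $z\in X_w$ satisfy $\Sigma_w(z)=E$.

For these $z$, the point $y'$ lies on a line of $E$, which leaves at most $\ell\tau$ possibilities. Fix $y'$. By (\ref{transport}), $\Sigma_{y'}(z)^w\subseteq E$. So each line of $\Sigma_{y'}(z)$ lies in a plane through $w$ and $y'$ whose block at $w$ is contained in $E$. There are at most $(\tau-1)/q$ such planes, and together they contain at most $\tau$ lines through $y'$. Since $\Sigma_{y'}(z)$ is generated by $j$ lines, there are at most $\tau^j$ possibilities for it.

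Now (\ref{inj}) gives $\ell^2/(9c_2)\leq\ell\tau^{j+1}$. As $c_2\leq\tau^2$, we obtain $\ell\leq9\tau^{J+2}\leq9k^{1/4}$. This contradicts $\ell>\sqrt k$.
\end{pf}

\section{Proofs of the main theorems}

Only finitely many distance-regular graphs have a given valency $k\geq3$ \cite{bdkm}. So in both theorems we may assume, by enlarging $D_0$, that $k$ is large in terms of $\ep$.

\medskip\noindent\textbf{Proof of Theorem~\ref{main2}}:
Put $\gamma:=\ep/(2+\ep)$. Then $\ell/m>k/m^2\geq k^{\gamma}$, so (\ref{standing}) holds. By Proposition~\ref{classical}, $\G$ has classical parameters $(D,q,\alpha,\beta)$ with $\alpha\leq q$, $\beta=\ell-1$ and $[D]=m$. By Proposition~\ref{small}, $q\leq k^{\delta}\leq k^{\gamma/12}$. Hence $\beta\geq5q^3[D]$, and Theorem~\ref{lvk} applies.

The Gosset graph has diameter three. The Doob graphs and the halved cubes satisfy $a_1^2<8k$, whereas here $a_1^2\geq(\ell-2)^2\geq k^{1+\gamma}/4$. The four families in the statement remain.\hfill$\Box$

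\medskip\noindent\textbf{Proof of Theorem~\ref{main1}}:
As $k^{\ep}\geq24$, Proposition~\ref{geom} shows that $\G$ is geometric with $m\leq3k/a_1\leq3k^{(1-\ep)/2}$. Since $(1-\ep)(2+\ep)<2$, we have $m^{2+\ep}\leq k$ for large $k$. Now apply Theorem~\ref{main2}.\hfill$\Box$

\medskip\noindent\textbf{Remark}: The value of $D_0$ given by the proof is very large, and we have not tried to reduce it. The hypothesis $c_2\geq2$ is needed for the planes in Section 5, and our argument does not cover $c_2=1$.

\begin{thebibliography}{99}
\bibitem{bdkm} S. Bang, A. Dubickas, J. H. Koolen and V. Moulton, There are only finitely many distance-regular graphs of fixed valency greater than two, {\em Adv. Math.} 269 (2015), 1--55.
\bibitem{bhk} S. Bang, A. Hiraki and J. H. Koolen, Delsarte clique graphs, {\em European J. Combin.} 28 (2007), 501--516.
\bibitem{bi} E. Bannai and T. Ito, {\em Algebraic Combinatorics I: Association Schemes}, Benjamin/Cummings, Menlo Park, 1984.
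\bibitem{bcn} A. E. Brouwer, A. M. Cohen and A. Neumaier, {\em Distance-Regular Graphs}, Springer, Berlin, 1989.
\bibitem{bw} A. E. Brouwer and H. A. Wilbrink, The structure of near polygons with quads, {\em Geom. Dedicata} 14 (1983), 145--176.
\bibitem{god} C. D. Godsil, Geometric distance-regular covers, {\em New Zealand J. Math.} 22 (1993), 31--38.
\bibitem{kb} J. H. Koolen and S. Bang, On distance-regular graphs with smallest eigenvalue at least $-m$, {\em J. Combin. Theory Ser. B} 100 (2010), 573--584.
\bibitem{kp} J. H. Koolen and J. Park, Shilla distance-regular graphs, {\em European J. Combin.} 31 (2010), 2064--2073.
\bibitem{lk1} C. Lv and J. H. Koolen, Bounding the parameter $\beta$ of a distance-regular graph with classical parameters, arXiv:2410.22994.
\bibitem{lk2} C. Lv and J. H. Koolen, On the characterization of geometric distance-regular graphs, arXiv:2601.10330.
\bibitem{met91} K. Metsch, Improvement of Bruck's completion theorem, {\em Des. Codes Cryptogr.} 1 (1991), 99--116.
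\bibitem{met99} K. Metsch, On a characterization of bilinear forms graphs, {\em European J. Combin.} 20 (1999), 293--306.
\end{thebibliography}

\end{document}
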